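# Minimal projections and maximal sections of ℓ_p-balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the sharp dimension-free lower bound for hyperplane projections of $B_q^n$ for every $1<q<2$. This establishes the phase transition at $q=4/3$ suggested by the work of Barthe and Naor. We also find the sharp dimension-free upper bound for sections of real and complex $B_p^n$, for every $p>2$ and every codimension. In all sufficiently large dimensions we identify the extremal hyperplanes exactly.

## 1. Results

Let $\mathbb K=\mathbb R$ or $\mathbb C$ and $d=\dim_{\mathbb R}\mathbb K$. For a $\mathbb K$-subspace $H\subset\mathbb K^n$ of codimension $k<n$, and for a unit vector $a\in\mathbb R^n$, put
$$A_p(H)=\frac{\operatorname{vol}(B_p^n(\mathbb K)\cap H)}{\operatorname{vol}B_p^{n-k}(\mathbb K)},\qquad P_q(a)=\frac{\operatorname{vol}(\operatorname{Proj}_{a^\perp}B_q^n(\mathbb R))}{\operatorname{vol}B_q^{n-1}(\mathbb R)}.$$
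Throughout, $2<p<\infty$ and $1/p+1/q=1$. Let $a^{(m)}=(e_1+\dots+e_m)/\sqrt m$. We identify normals that differ by permuting coordinates or multiplying them by unimodular scalars. The limiting values along the main diagonals $a^{(n)}$, for real sections, complex sections and projections, are
$$G_{\mathbb R}=\sqrt{\frac{6\,\Gamma(1+1/p)^3}{\pi\,\Gamma(1+3/p)}},\qquad G_{\mathbb C}=\frac{2\,\Gamma(1+2/p)^2}{\Gamma(1+4/p)},\qquad G_{\rm P}=\sqrt{\frac2{p\sin(\pi/p)}}.$$

### Previous results

*Projections.* Szarek's inequality [Sz] shows that $a^{(2)}$ minimizes $P_1$. Barthe and Naor [BN] found the extremal hyperplane projections of all the balls $B_q^n$, except for the minimum when $1<q<2$. They observed that for $q>4/3$ the diagonal beats $a^{(2)}$ in high dimensions, which König [Ko] quantified. Eskenazis, Nayar and Tkocz [ENT] proved that $a^{(2)}$ is the minimizer for $q<1+10^{-12}$.

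*Real sections.* Ball [Ba1, Ba2] proved $A_\infty(H)\le2^{k/2}$, and Vu [Vu] recently settled the cube for all $n,k$. Oleszkiewicz [Ol] showed that $2^{1/2-1/p}\ge G_{\mathbb R}$ exactly when $p\ge p_0\approx26.265$. After [ENT] treated $p>10^{15}$, Brazitikos and Eskenazis [BE] proved $A_p(a^\perp)\le\max\{2^{1/2-1/p},G_{\mathbb R}\}$ for all real hyperplanes. For $p<p_0$ this identifies the maximizer only asymptotically. In codimension $k$, Barthe's inequality [Bar2] gives the dimension-free bound $e^{k(1/2-1/p)}$.

*Complex sections.* Oleszkiewicz and Pełczyński [OP] proved that $a^{(2)}$ is optimal for the polydisc. Jakimiuk and König [JK] showed that it remains optimal for $p>10^{56}$ and $n<p/1520$. They also showed that $G_{\mathbb C}>2^{1-2/p}$ for every $p>2$, and that $a^{(n)}$ beats $a^{(2)}$ when $n\ge p\ge140$. To my knowledge, the sharp dimension-free bound was not known for any $p\in(2,\infty)$.

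### New results

**Theorem A.** For all $n\ge2$ and all unit vectors $a\in\mathbb R^n$,
$$P_q(a)\ge\begin{cases}2^{1/2-1/q},&1<q\le4/3,\\ G_{\rm P},&4/3<q<2.\end{cases}$$
In the first case equality holds only for $a^{(2)}$. In the second case the constant is optimal, and $a^{(n)}$ is the unique minimizer for all $n\ge n_0(q)$.

**Theorem B.** Let $M=\max\{2^{d(1/2-1/p)},G_{\mathbb K}\}$. Every subspace $H\subset\mathbb K^n$ of codimension $k$ satisfies
$$A_p(H)\le M^k.$$
For every $p$ and $k$ this is the best bound independent of $n$. It is attained when $\mathbb K=\mathbb R$, $p\ge p_0$ and $n\ge2k$. In the complex case $M=G_{\mathbb C}$.

**Theorem C.** There is an absolute constant $n_0$ such that for $n\ge n_0$ and every $p\in(2,\infty)$, each maximal hyperplane section of $B_p^n(\mathbb K)$ is orthogonal to $a^{(2)}$ or to $a^{(n)}$. For $\mathbb K=\mathbb C$ and $n,p\to\infty$, the maximizer switches from $a^{(2)}$ to $a^{(n)}$ at $n=(1+o(1))\,p/(6\log2)$.

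The case $\mathbb K=\mathbb R$, $k=1$ of Theorem B is the theorem of [BE], which we do not use. We do not compute $n_0$ or $n_0(q)$. In small dimensions the exact extremizers remain undetermined whenever the Gaussian constant is the optimal one.

We use the Fourier framework of Haagerup [Haa] and Ball, with two main new tools. Lemma 1 shows that the logarithms of the relevant Fourier transforms have Taylor coefficients of one sign. Proposition 4 is a concavity principle valid on every subspace of $\ell_p^n$.

Below, $c$ and $C$ denote positive absolute constants.

## 2. The common structure

We treat three models together. In the two *section models*, $X\in\mathbb K$ has density proportional to $e^{-|x|^p}$, and $b=d/2$. In the *projection model*, $X\in\mathbb R$ has density proportional to $|x|^{p-2}e^{-|x|^p}$, with $d=1$ and $b=-1/2$. Put $\sigma^2=\mathbb E|X|^2/d$ and define an entire function $\Phi$ by
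$$\mathbb Ee^{i\langle t,X\rangle}=\Phi(\sigma^2|t|^2/2).$$

**Lemma 1.** There is a random variable $R\in(0,1)$ such that
$$\Phi'(u)=-\mathbb E\,\Phi(Ru).\tag{1}$$
All derivatives of $\Phi$ are bounded by $1$ on $[0,\infty)$, and $\Phi$ has a first positive zero $z\ge1$. Put $\varepsilon=1-\mathbb ER$. On $[0,z)$, both
$$K=-\log\Phi=u+\varepsilon u^2/2+\cdots\qquad\text{and}\qquad K_1=-\log(-\Phi')$$
are sums of power series with nonnegative coefficients.

*Proof.* Let $\alpha=2/p$. Then $\mathbb E|X|^{2k}=\Gamma(\beta+\alpha k)/\Gamma(\beta)$, where $\beta=d/p$ for sections and $\beta=1-1/p$ for projections. We have
$$\Phi(u)=\sum_k\mu_k\frac{(-u)^k}{k!},\qquad \mu_k=\frac{\mathbb E|X|^{2k}}{(2\sigma^2)^k(d/2)_k},$$
and therefore
$$\frac{\mu_{k+1}}{\mu_k}=\frac1{2\sigma^2\Gamma(1-\alpha)}\Big(\alpha+\frac{\beta-d/p}{k+d/2}\Big)\int_0^1x^{\alpha k}x^{\beta+\alpha-1}(1-x)^{-\alpha}dx.$$
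(For real sections this Beta representation also appears in [BE].) Since $\beta\ge d/p$, the right side is a product of moment sequences of positive measures on $(0,1]$ and $(0,1)$. It equals $1$ at $k=0$. Thus $\mu_{k+1}/\mu_k=\mathbb ER^k$, which is (1). The derivative bounds follow from $|\Phi|\le1$, and they give $z\ge1$.

Equation (1) and its derivative read
$$K'(u)=\mathbb E\,e^{K(u)-K(Ru)},\qquad K_1'(u)=\mathbb E\,R\,e^{K_1(u)-K_1(Ru)}.$$
If $K=\sum c_ju^j$, then $(k+1)c_{k+1}$ is the coefficient of $u^k$ in $\mathbb E\exp\sum_jc_j(1-R^j)u^j$. By induction all $c_j\ge0$. The same argument applies to $K_1$.

By (1), $-\Phi'>0$ on $[0,z)$. Hence both functions are analytic there, and Pringsheim's theorem shows that their series converge there. Finally, $K(Ru)\le RK(u)$ and Jensen's inequality give $K'\ge e^{\varepsilon K}$. So $K$ blows up in finite time, and $z<\infty$. ∎

In particular $1-u\le\Phi(u)\le e^{-u}$ on $[0,z]$. Write $\Phi_0=\Phi\mathbf 1_{[0,z]}$, let $w=K^{-1}:[0,\infty)\to[0,z)$, and set
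$$\Delta(s)=\frac{s^{1+b}}{\Gamma(1+b)}\int_0^\infty|v^b-w(v)^b|e^{-sv}dv,\qquad r(s)=\Big(\frac{1+\sqrt2}{\sqrt s+\sqrt{s-1}}\Big)^2.$$

**Lemma 2.** For $s\ge2$ we have $\Delta(s)\ge\Delta(2)/(s-1)$ in the section models, and $\Delta(s)\ge r(s)\Delta(2)$ in the projection model. Also $\Delta(2)\ge c\varepsilon$.

*Proof.* Put
$$\kappa=1/w'=K'\circ w,\qquad Q=v/w-1,\qquad \chi=(e^v-1-v)/v.$$
By convexity of $K$, the function $Q$ is positive and increasing, and $1+Q\le\kappa$. We first show that $Q/\chi$ is nonincreasing.

Convexity of $K_1=K-\log K'$ says that $(K''/K')'\le K''$. Since $\kappa'=(K''/K')\circ w$, this is $\kappa''\le\kappa'$. Thus $\kappa$ is a concave function of $e^v$, with $\kappa(0)=1$ and $\kappa'(0)=\varepsilon<1$.

Fix $v>0$. Choose $\xi\in(0,1)$ so that $\tilde\kappa(x)=1+\xi(e^x-1)$ agrees with $\kappa$ at $v$. Then $\tilde\kappa\le\kappa$ on $[0,v]$, so the corresponding function $\tilde Q$ satisfies $\tilde Q(v)\le Q(v)$. Write $\mathcal Eg(x)=xg'(x)/g(x)$. Direct differentiation gives
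$$\mathcal EQ=(1+1/Q)\big(1-(1+Q)/\kappa\big).$$
Hence $\mathcal EQ(v)\le\mathcal E\tilde Q(v)$.

Let $\rho=1/\tilde\kappa$ and $Z=e^x-1$, so that $\tilde Q(v)=\xi\int_0^vZ\rho\big/\int_0^v\rho$. Denote by $\langle\cdot\rangle_g$ the average on $[0,v]$ with weight $g$. Integration by parts gives $\mathcal E(\int_0^vg)=1+\langle\mathcal Eg\rangle_g$. The functions $Z,\mathcal EZ$ increase, while $\rho,\mathcal E\rho$ decrease. Chebyshev's correlation inequality therefore gives
$$\mathcal E\tilde Q=\langle\mathcal EZ\rangle_{Z\rho}+\big(\langle\mathcal E\rho\rangle_{Z\rho}-\langle\mathcal E\rho\rangle_\rho\big)\le\langle\mathcal EZ\rangle_Z=\mathcal E\chi.$$
So $Q/\chi$ is nonincreasing.

For our three values of $b$, the quantity $\omega=|1-(1+Q)^{-b}|$ is a concave function of $Q$ vanishing at $0$. Hence $\omega/\chi$ is nonincreasing too. Its average with weight $\chi v^be^{-sv}$ is therefore nondecreasing in $s>1$. That average is $\Delta(s)/\Delta_*(s)$, where
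$$\Delta_*(s)=\frac{s^{1+b}}{\Gamma(1+b)}\int_0^\infty\chi v^be^{-sv}dv=\sum_{k\ge1}\frac{(1+b)_k}{(k+1)!}s^{-k}.$$
For $b\le1$ these coefficients are nonincreasing, so $(s-1)\Delta_*(s)$ is nondecreasing. For $b=-1/2$ the sum equals $(\sqrt s+\sqrt{s-1})^{-2}$. This proves the first two assertions. The last follows from $Q\ge\varepsilon w/2\ge\varepsilon(1-e^{-v})/2$. ∎

## 3. Sections: proof of Theorem B

Let $f$ be the density of $X$, and put $M_2=2^{d(1/2-1/p)}$. Then
$$A_p(H)=f(0)^{n-k}\int_He^{-\|x\|_p^p}dx.$$
In particular $A_p$ is multiplicative under direct sums, and $A_p((a^{(2)})^\perp)=M_2$. Direct sums of $k$ hyperplanes, with normals $a^{(2)}$ or with normals $a^{(m)}$ for large $m$, give the sharpness assertions. (For the limit, see Lemma 9(i).)

### 3.1 An integral inequality

Put
$$\Psi(s)=\frac1{\Gamma(b)}\int_0^\infty|\Phi(u/s)|^su^{b-1}du,\qquad D=1-\Psi(2),\qquad\theta(s)=e^{-(s-2)/200}.$$

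**Lemma 3.** We have $|\Phi|\le0.284$ on $[z,\infty)$. For $s\ge2$,
$$\Psi(s)\le1-\frac{\theta(s)D+(1-\theta(s))\Delta(2)}{s-1}\le\max\{1,\Psi(2)\}.\tag{2}$$

*Proof.* The variable $X$ is a scale mixture of uniform variables on the unit ball of $\mathbb K$. Its characteristic function is thus $\mathbb E\,j(\rho|t|)$ for a random $\rho>0$, where $j(x)=\sin x/x$ or $2J_1(x)/x$.

The function $j$ decreases to its first zero and afterwards lies in $[-\delta_-,\delta_+]$. Here $(\delta_-,\delta_+)=(0.2173,0.1284)$ or $(0.133,0.065)$, respectively. For $x'\ge x$,
$$-\delta_-\le j(x')\le\max\{j(x),\delta_+\}\le\delta_++\frac{1-\delta_+}{1+\delta_-}\,(j(x)+\delta_-).$$
Take expectations, with $x$ corresponding to the zero $z$. On $[z,\infty)$ we get $|\Phi|\le\delta:=(\delta_++\delta_-)/(1+\delta_-)$. So $\delta\le0.284$ for $b=1/2$ and $\delta\le0.175$ for $b=1$. In both cases $\log(1/\delta)\ge1+b/2+1/200$.

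Substituting $u=w(v)$ on $[0,z]$ and integrating by parts gives
$$\Psi(s)=1-\Delta(s)+T(s),\qquad T(s)=\frac{s^b}{\Gamma(b)}\int_z^\infty|\Phi|^su^{b-1}du.$$
Since $s-1\le e^{s-2}$ and $s/2\le e^{(s-2)/2}$,
$$T(s)\le(s/2)^b\delta^{s-2}T(2)\le\frac{\theta(s)T(2)}{s-1}.$$
Now apply Lemma 2 and $T(2)=\Delta(2)-D$. ∎

Let $\tau_i=|\operatorname{Proj}_{H^\perp}e_i|^2$, so that $\sum\tau_i=k$. Indices with $\tau_i=0$ are omitted from expressions involving $1/\tau_i$.

The geometric Brascamp–Lieb inequality [Ba2, Bar1] states that $\int\prod g_i(\pi_it)^{\tau_i}dt\le\prod(\int g_i)^{\tau_i}$ for $g_i\ge0$, whenever the $\pi_i$ are orthogonal projections with $\sum\tau_i\pi_i=\mathrm{Id}$. Apply it on $H^\perp$ to the $\mathbb K$-lines spanned by the vectors $\operatorname{Proj}_{H^\perp}e_i$. If all $\tau_i\le1/2$, Fourier inversion gives
$$A_p(H)=G_{\mathbb K}^k\,\pi^{-dk/2}\int_{H^\perp}\prod_i\Phi(|t_i|^2)\,dt\le G_{\mathbb K}^k\prod_i\Psi(1/\tau_i)^{\tau_i}\le M^k.\tag{3}$$
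The estimate also shows that the integral converges absolutely. In the last step we used (2) and $G_{\mathbb K}\Psi(2)=M_2$, which is the equality in (3) for the normal $a^{(2)}$.

### 3.2 A concavity principle

**Proposition 4.** Let $E\subset\mathbb K^n$ be a subspace and $\ell$ a nonzero linear functional on $E$. Put
$$Z(\lambda)=\int_Ee^{-\|x\|_p^p-\lambda|\ell(x)|^p}dx.$$
Then $Z^{-p/d}$ is concave on $[0,\infty)$.

*Proof.* Choose $e\in E$ with $\ell(e)=1$, and put $g(t)=\int_{\ker\ell}e^{-\|x+te\|_p^p}dx$. This depends only on $|t|$. We claim that $-\log g(t)$ is a concave function of $t^p$ for $t>0$.

For $\eta,\xi\in\mathbb K$, Hanner's function [Han]
$$t\mapsto|\eta+t\xi|^p+|\eta-t\xi|^p$$
is concave in $t^p$. For real scalars it suffices to take $\eta=\xi=1$. The derivative with respect to $t^p$ is then $(1+y)^{p-1}+\operatorname{sgn}(1-y)|1-y|^{p-1}$ with $y=1/t$, and this increases in $y$. The complex case follows because $|x|^p$ is a constant multiple of the average of $|\operatorname{Re}(e^{i\vartheta}x)|^p$ over $\vartheta$.

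Following Borell's approach to geometric inequalities [Bo], let $W$ be standard Brownian motion in $\ker\ell$, realized on Wiener space. The Boué–Dupuis formula ([BD]; see [HW] for unbounded functionals) states that
$$-\log\mathbb Ee^{-\|W_N+te\|_p^p}=\inf_v\mathbb E\Big[\Big\|W_N+\int_0^Nv+te\Big\|_p^p+\frac12\int_0^N|v|^2\Big],$$
where the infimum is over adapted drifts.

The drifts of finite cost form a vector space. It does not depend on $t$ and is invariant under the substitution $W\mapsto-W$. So we may write $v=v_-+tv_+$, with $v_-$ odd and $v_+$ even in $W$, and take the infimum over these pairs. Put
$$\eta=W_N+\int_0^Nv_-,\qquad \xi=e+\int_0^Nv_+.$$
Then $\eta$ is odd and $\xi$ is even, so the cost equals
$$\tfrac12\,\mathbb E\Big[\|\eta+t\xi\|_p^p+\|\eta-t\xi\|_p^p+\int_0^N|v_-|^2+t^2\int_0^N|v_+|^2\Big].$$
This is concave in $t^p$, and hence so is the infimum. As $N\to\infty$, a normalizing constant times $\mathbb Ee^{-\|W_N+te\|_p^p}$ converges to $g(t)$. The claim follows.

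Let $\beta=d/p$. Up to a constant factor,
$$Z(\lambda)=\int_0^\infty u^{\beta-1}h(u)\,du,\qquad h(u)=e^{-\lambda u}g(u^{1/p}),$$
and $h$ is log-convex. Choose $h_0(u)=c_1e^{-c_2u}$ with the same integrals as $h$ against $u^{\beta-1}$ and $u^\beta$. Unless $h=h_0$, the set $\{h<h_0\}$ is an interval $(u_1,u_2)$, and the two moment conditions force it to be bounded. Thus
$$\int_0^\infty(u-u_1)(u-u_2)(h-h_0)u^{\beta-1}du\ge0.$$
This says that $ZZ''\ge(1+1/\beta)Z'^2$, which is the required concavity. ∎

### 3.3 Induction on the codimension

The case $k=0$ is trivial. Fix $n>k\ge1$, and let $H$ attain the maximum $A^*$ of $A_p$ in codimension $k$. We may assume $A^*\ge M_2M^{k-1}$. We show that then all $\tau_i\le1/2$, so that (3) finishes the proof.

Suppose $\tau_1>1/2$. Then $H$ belongs to a family of graphs
$$H_t=\{(t\ell(x),x):x\in E\}.$$
Here $E\subset\mathbb K^{n-1}$ has codimension $k-1$, the functional $\ell$ has Euclidean norm one on $E$, and $\tau_1=1/(1+t^2)$. So $H=H_t$ for some $t\in[0,1)$.

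Put $\zeta=(f(0)^{n-k}Z/A^*)^{-p/d}$. For every $y\ge0$ we have $A_p(H_y)=(1+y^2)^{d/2}f(0)^{n-k}Z(y^p)$. The inductive hypothesis gives $\zeta(0)\ge2^{p/2-1}$, and maximality of $A^*$ gives $\zeta(1)\ge2^{p/2}$. By Proposition 4,
$$(1+t^2)^{p/2}=\zeta(t^p)\ge2^{p/2-1}(1+t^p).$$
This contradicts the strict convexity of $x^{p/2}$. Theorem B is proved. ∎

For $k=1$ the assumption $A^*\ge M_2$ always holds. Hence
$$\text{every maximizing hyperplane has a unit normal with }\max_i|a_i|^2\le1/2.\tag{4}$$

## 4. Projections: the inequality in Theorem A

We now use the projection model. For independent copies $X_i$ of $X$, Barthe and Naor [BN] proved
$$P_q(a)=\mathbb E\Big|\sum a_iX_i\Big|\Big/\mathbb E|X|.$$
Put $\tau_i=a_i^2$, arranged in decreasing order, and $\mathcal I[h]=\frac1{2\sqrt\pi}\int_0^\infty h(u)u^{-3/2}du$. From $|x|=\frac2\pi\int_0^\infty(1-\cos tx)t^{-2}dt$ we get
$$S(a):=P_q(a)/G_{\rm P}=\mathcal I\Big[1-\prod_i\Phi(\tau_iu)\Big].$$

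For $n=2$ we have $P_q(a)=\|a\|_p$. Hence $F:=S(a^{(2)})$ satisfies
$$F^2=2^{2/p-2}\,p\sin(\pi/p).$$
The function $\log F$ is strictly concave in $1/p$ and vanishes at $p=2$ and $p=4$. Thus $F>1$ for $2<p<4$, and $F$ decreases from $1$ on $[4,\infty)$. We must prove $S(a)\ge\min\{1,F\}$.

Integration by parts gives $\mathcal I[1-\Phi_0(u/s)^s]=1+\Delta(s)$. Therefore
$$F=1+\Delta(2)-T,\qquad T:=\mathcal I\big[\Phi(u/2)^2\mathbf 1_{u>2z}\big].$$
Let $\phi(t)=\mathbb E\cos tX$. Cauchy–Schwarz gives $\phi'^2\le\sigma^2(1-\phi^2)$, so $\phi(t)\ge\cos\sigma t$ for $\sigma t\le\pi/2$. It follows that
$$\Delta(2)\le\frac1{\sqrt\pi}\int_0^\pi\frac{\sin x}x\,dx-1<0.045.\tag{5}$$

We also need a comparison between exponents. For $p<p'$, Bernstein's theorem gives $e^{-x^p}=\int e^{-yx^{p'}}d\nu(y)$ with $\nu\ge0$. Differentiating and dividing by $x$ shows that $X$ for the exponent $p$ is a scale mixture of $X$ for the exponent $p'$. Any scale $\rho$ satisfies $\mathbb E\rho^{2k+2}\ge\mathbb E\rho^{2k}\,\mathbb E\rho^2$. Consequently
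$$\inf_t\phi(t)\quad\text{and}\quad\mathbb ER^k=\mu_{k+1}/\mu_k\quad\text{are nonincreasing in }p.\tag{6}$$

### 4.1 The oscillating part of Φ

Let $m_j=\mathbb E|X|^j=\Gamma(1+(j-1)/p)/\Gamma(1-1/p)$. We assign parameters $\delta$ and $\lambda$ to six ranges $(p_-,p_+]$ as follows. The quantities $I$ and $\mathsf m$ are defined in the proof of Lemma 5.

| $(p_-,p_+]$ | $\delta$ | $\lambda$ | $1-F(p_-)\ge$ | $(m_2,m_4,m_6)$ at $p_+$, rounded | $\mathsf m\ge$ | $I\le$ |
|---|---|---|---|---|---|---|
| $(2,14/3]$ | .72 | 0 | – | .7746, .7615, .8744 | .46 | 19 |
| $(14/3,6]$ | .812 | .185 | .0105 | .8219, .7851, .8333 | .307 | 34 |
| $(6,8]$ | .9 | .36 | .027 | .8643, .8158, .8228 | .18 | 66 |
| $(8,12]$ | .95 | .5 | .0459 | .9079, .8587, .8398 | .085 | 146 |
| $(12,20]$ | .99 | .59 | .066 | .9438, .9046, .8788 | .03 | 402 |
| $(20,\infty)$ | 1 | $1-1/\sqrt8$ | .084 | – | – | – |

By (5) and the fourth column,
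$$\lambda T\le1-F\qquad\text{for }p>14/3.\tag{7}$$

**Lemma 5.** $|\Phi|\le\delta$ on $[z,\infty)$.

*Proof.* The last row is trivial. Let $g$ be the density of $|X|$, so that $t\phi(t)=-\int_0^\infty g'(x)\sin tx\,dx$.

*Large $t$.* For $p\ge4$, integration by parts gives
$$I:=\int_0^\infty\frac{g'^2}g=\mathbb E\big[(p-2)|X|^{-2}+p(p-1)|X|^{p-2}\big]=\frac{\Gamma(2-3/p)}{\Gamma(1-1/p)}\Big(p^2+1+\frac3{p-3}\Big).$$
Bounding each factor by its extreme value at an endpoint gives the last column. In the first row this is done on $[4,14/3]$. By Cauchy–Schwarz, $t^2\phi^2\le I(1-\phi^2)$; compare [Zh]. Hence $\phi(t)^2\le I/(I+t^2)\le\delta^2$ for $t\ge4.25$.

For $p\le4$, put $y=1-2/p$. Then
$$\max g=\frac{2(y/e)^y}{(1-y)\,\Gamma((1+y)/2)}.$$
This is log-convex on $[0,1/2]$, because the second derivative of its logarithm is at least $3-\pi^2/8$. Its endpoint values are below $1.401$. Since $g$ is unimodal, $|\phi(t)|\le2.802/t$. This is at most $0.72$ for $t\ge3.9$.

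*The lower bound.* Put $y=1-x^2/\pi^2$. The product formula for the cosine gives
$$1+\cos x=\frac{\pi^2}8y^2\prod_{j\ge1}\Big(1+\frac y{4j(j+1)}\Big)^2\ge\frac{\pi^2}{16}y^2(2+y).$$
This is Weierstrass's product inequality for $y\ge-2$, and it is trivial otherwise. With $\xi=t^2/\pi^2$ we obtain
$$1+\phi(t)\ge\frac{\pi^2}{16}\big(3-7m_2\xi+5m_4\xi^2-m_6\xi^3\big).$$

Let $\mathsf m$ be the minimum of this cubic on $[0,1.831]$ for $p=p_+$. The interval covers $t\le4.25$. In the five rows the minimum occurs at the smaller critical point, $\xi\approx1.252,\ 1.165,\ 1.124,\ 1.086,\ 1.054$. The table gives $\pi^2\mathsf m/16\ge1-\delta$. Together with the large-$t$ bound, this shows that $\phi\ge-\delta$ everywhere for $p=p_+$. By (6), the same holds for all $p\le p_+$.

*The remaining upper bound.* Let $t_0\le t_1$ be the first positive zeros of $\phi$ and $\phi'$. Then $\phi\le0$ on $[t_0,t_1]$, and $\phi(t)\le m_2(t-t_1)^2/2$ for $t\ge t_1$.

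We have $\sin x/x\ge(1-x^2/\pi^2)/2$. This follows from the sine product for $|x|\le2\pi$ and is trivial beyond. Applying it to $-\phi'(t)/t$ gives
$$t_1\ge\pi\sqrt{m_2/m_4},\qquad m_4/m_2=\Gamma(1+3/p)/\Gamma(1+1/p).$$
For $p\ge4$ we have $m_4/m_2\le\Gamma(7/4)/\Gamma(5/4)$ and $m_2\le1$. Hence $t_1\ge3.1$, and $\phi<0.7$ on $[t_0,4.25]$. For $p\le4$ we have $m_4/m_2\le1.51$ and $m_2\le0.74$. Hence $t_1\ge2.55$, and $\phi<0.7$ on $[t_0,3.9]$. ∎

Define
$$\eta(s)=\sqrt{s/2}\,\big(\lambda+(1-\lambda)r(s)\big).$$

**Lemma 6.** There is $\nu\le\log(1/\delta)$ such that $\eta(s)\ge\max\{2/s,\ \delta e^{-\nu(s-3)}\}$ for all $s\ge2$.

*Proof.* We have $(\log r)'=-1/\sqrt{s(s-1)}$ and $(\log r)''\ge s^{-2}$. In particular $(2/s)^{\sqrt2}\le r(s)\le1$, which gives $\eta(s)\ge2/s$.

In the first three rows put $\omega=(1-\lambda)r(3)/(\lambda+(1-\lambda)r(3))$, where $r(3)=0.58879\ldots$. Then $\omega\ge1/2$. By AM–GM,
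$$\eta(s)\ge\eta(3)(s/3)^{1/2}(r(s)/r(3))^\omega.$$
The right side is log-convex. It is therefore at least $\eta(3)e^{-\nu(s-3)}$, with $\nu=\omega/\sqrt6-1/6$. In these rows $\eta(3)\ge0.721,\ 0.814,\ 0.902$ and $\nu\le0.242,\ 0.129,\ 0.043$, respectively. This suffices.

In the last three rows take $\nu=0$ and put $\omega=1/\sqrt8$. The bound $r(s)\ge(2/s)^{\sqrt2}$ and AM–GM give
$$\eta(s)\ge\Big(\frac\lambda{1-\omega}\Big)^{1-\omega}\Big(\frac{1-\lambda}\omega\Big)^\omega.$$
The right side is at least $0.957,\ 0.993,\ 1$, respectively. ∎

### 4.2 The case τ₁ ≤ 1/2

Put $s_i=1/\tau_i$. The next lemma refines Haagerup's AM–GM step.

**Lemma 7.** Let $h_i(u)=\Phi_0(\tau_iu)^{s_i}+\eta(s_i)\Phi(\tau_iu)^2\mathbf 1_{\tau_iu>z}$. Then
$$\prod_i|\Phi(\tau_iu)|\le\sum_i\tau_ih_i(u).$$

*Proof.* Put $y_i=|\Phi(\tau_iu)|$, $J=\{i:\tau_iu>z\}$ and $\tau_J=\sum_{i\in J}\tau_i$. Let $\Pi=\prod_{i\notin J}y_i$, so that $\Pi\le e^{-(1-\tau_J)u}$. For $i\in J$, Lemma 6 and $z\ge1$ give
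$$2\tau_i\eta(s_i)\ge(2/s_i)^2\ge e^{-(s_i-2)}\ge e^{-(1-2\tau_i)u}.\tag{8}$$

If $J$ is empty, the assertion is AM–GM.

If $J=\{i\}$, AM–GM gives
$$\sum_{j\ne i}\tau_jh_j\ge(1-\tau_i)\Pi^{1/(1-\tau_i)}\ge\tfrac12e^{(1-2\tau_i)u}\Pi^2.$$
By (8), adding $\tau_ih_i$ gives a total of at least $y_i\Pi$.

If $J=\{i,j\}$, then (8) gives $\tau_ih_i+\tau_jh_j\ge e^{-(1-\tau_J)u}y_iy_j\ge\Pi y_iy_j$.

If $|J|\ge3$, then $|J|\ge3\tau_J$. Lemmas 5 and 6 give
$$\prod_{i\in J}\eta(s_i)^{\tau_i}\ge\delta^{\tau_J}e^{-\nu(|J|-3\tau_J)}\ge\delta^{|J|-2\tau_J}\ge\prod_{i\in J}y_i^{1-2\tau_i}.$$
Therefore $\sum_i\tau_ih_i\ge\prod_ih_i^{\tau_i}\ge\prod_iy_i$. ∎

Integrating and using Lemma 2, we obtain
$$\begin{aligned}S(a)&\ge\sum_i\tau_i\Big(1+\Delta(s_i)-\sqrt{2/s_i}\,\eta(s_i)T\Big)\\&\ge1+\sum_i\tau_i\Big(r(s_i)(F-1)-(1-r(s_i))\lambda T\Big)\ \ge\ \min\{1,F\}.\end{aligned}\tag{9}$$
The last step uses $\lambda=0$ in the first row and (7) in the others.

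If $a\ne a^{(2)}$, at least three $\tau_i$ are nonzero. For almost every large $u$ the corresponding $y_i$ lie in $(0,\delta)$, and Lemma 7 is then strict. So (9) is strict.

### 4.3 The case τ₁ > 1/2

Put $\tau'=1-\tau_1$ and $\gamma=1/2-1/p$. As [BE] do for sections, we combine a Brascamp–Lieb bound with a doubling of the small coordinates.

Barthe's reverse Brascamp–Lieb inequality [Bar1] states the following. If the $u_i$ are unit vectors with $\sum c_iu_i\otimes u_i=\mathrm{Id}$, then
$$\int\sup\Big\{\prod g_i(y_i)^{c_i}:x=\sum c_iy_iu_i\Big\}\,dx\ge\prod\Big(\int g_i\Big)^{c_i}.$$
Apply it on $a^\perp$, with $c_i=1-\tau_i$, $\sqrt{c_i}\,u_i=\operatorname{Proj}_{a^\perp}e_i$ and $g_i(y)=\exp(-c_i^{q/2-1}|y|^q)$. The supremum is $e^{-\|x\|^q}$ for the norm whose unit ball is $\operatorname{Proj}_{a^\perp}B_q^n$. Hence
$$P_q(a)\ge\prod_i(1-\tau_i)^{\gamma(1-\tau_i)}\ge e^{-\gamma h(\tau')},\qquad h(x)=x(1-\log x).$$

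The function $h$ increases on $[0,1]$. The function $L(p)=-\gamma^{-1}\log G_{\rm P}$ decreases, because $-\log G_{\rm P}$ is concave in $1/p$ and vanishes at $p=2$. Moreover,
$$h(1/2)<0.85<L(5/2),\qquad h(0.415)<0.782<L(3),\qquad h(0.32)<0.69<\log2.$$
This proves $S(a)>\min\{1,F\}$, with a margin depending only on $p$, except in the two cases
$$p\ge5/2,\ \ \tau_1/\tau'\le1.41;\qquad\qquad p\ge3,\ \ \tau_1/\tau'\le2.125.\tag{10}$$

**Lemma 8.** In the cases (10), $\Phi\le0$ on $[z,z\tau_1/\tau']$.

*Proof.* Let $z_j$ be the first positive zero of $\Phi^{(j)}$. By (1) and its derivatives, $z\le z_1\le z_2\le z_3$. Jensen's inequality gives $0=\mathbb E\Phi(Rz_1)\ge\Phi(z_1\mathbb ER)$, so $z_1\ge z/\mathbb ER$. Applied to $-\Phi'$ with weight $R$, it gives $z_2\ge z_1\mathbb ER/\mathbb ER^2\ge z/\mathbb ER^2$.

We have $\Phi\le0$ on $[z,z_1]$. Since $\Phi''$ decreases on $[0,z_2]$, we also have $\Phi(z_1+x)\le\Phi(z_1-x)\le0$ for $0\le x\le\min\{z_1-z,z_2-z_1\}$. Thus $\Phi\le0$ between $z$ and
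$$z\min\{2/\mathbb ER-1,\ 1/\mathbb ER^2\}\ \ge\ z/\mathbb ER.$$
Here $\mathbb ER=m_4/(3m_2^2)$ and $\mathbb ER^2=m_6/(5m_2m_4)$. At $p=5/2$ we have $\mathbb ER<0.7$. At $p=3$ we have $\mathbb ER<0.57$ and $\mathbb ER^2<0.46$. Now use (6). ∎

Assume (10), and put $U=\Phi(\tau_1u)$ and $Y=\prod_{i\ge2}\Phi(\tau_iu)$. Then
$$2S(a)=\mathcal I[1-U^2]+\mathcal I[1-Y^2]+\mathcal I[(U-Y)^2].$$
The first term equals $\sqrt{2\tau_1}\,F$. The second is at least $\sqrt{2\tau'}\min\{1,F\}$, by (9) applied to the vector in which each weight $\tau_i/(2\tau')$, $i\ge2$, occurs twice.

For $\tau'u\le z$, superadditivity of $K$ gives $Y\ge\Phi_0(\tau'u)$, and Lemma 8 gives $U\le\Phi_0(\tau_1u)$. So the third term is at least $\mathcal I[(\Phi_0(\tau'u)-\Phi_0(\tau_1u))^2]$.

If $V$ is a standard exponential variable, then $\Phi_0(u)=\mathbb P(w(V)>u)$. Let $V_-\le V_+$ be the minimum and maximum of two independent copies of $V$. By Fubini's theorem,
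$$\mathcal I\big[(\Phi_0(\tau'u)-\Phi_0(\tau_1u))^2\big]=\frac1{\sqrt\pi}\,\mathbb E\Big(\sqrt{\tau_1/w(V_+)}-\sqrt{\tau'/w(V_-)}\Big)_+.$$
The ratio $v/w(v)$ is increasing and exceeds $1$. Hence this expectation strictly decreases if $w(v)$ is replaced by $v$. The third term therefore exceeds
$$\mathcal I[(e^{-\tau'u}-e^{-\tau_1u})^2]=2-\sqrt{2\tau_1}-\sqrt{2\tau'}.$$
Altogether,
$$S(a)>1+\tfrac12\sqrt{2\tau_1}\,(F-1)+\tfrac12\sqrt{2\tau'}\,(\min\{1,F\}-1).$$
The right side is at least $F$ if $F\le1$, and at least $(1+F)/2$ if $F>1$. This proves the inequality in Theorem A and its equality case. ∎

## 5. Exact extremizers

Let $\tau_i=|a_i|^2$, in decreasing order. For sections write $S(a)=A_p(a^\perp)/G_{\mathbb K}$. When $\tau_1\le1/2$, the equality in (3) and AM–GM give
$$S(a)=\frac1{\Gamma(b)}\int_0^\infty\prod_i\Phi(\tau_iu)\,u^{b-1}du\le\sum_i\tau_i\Psi(1/\tau_i).\tag{11}$$

**Lemma 9.** The following hold with absolute constants, in the section models for all $p>2$ and in the projection model for $2<p\le4$.

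(i) $|S(a^{(n)})-1|\le C\varepsilon/n$ for $n\ge C$.

(ii) There is $\tau_*>0$ such that an extremizer with $\tau_1\le\tau_*$ must be $a^{(n)}$. Here an extremizer is a maximizer for sections and a minimizer for projections.

*Proof.* The densities involved have uniformly bounded total variation, so $|\Phi(x)|\le Cx^{-1/2}$. Together with Lemmas 1, 3 and 5, this gives
$$|\Phi(x)|\le(1+x)^{-c}\qquad(x\ge0).$$
Equation (1) and the derivative bounds give
$$|\Phi'(x)+\Phi(x)|\le\varepsilon x,\qquad|\Phi''(x)+\Phi'(x)|\le\varepsilon(1+x).\tag{12}$$
Hence $|\Phi(x)-e^{-x}|\le\varepsilon x^2/2$, and
$$|\Phi(u/n)^n-e^{-u}|\le\frac{\varepsilon u^2}{2n}(1+u/n)^{-c(n-1)}.\tag{13}$$
Integrating against $u^{b-1}$ proves (i).

For (ii), suppose $h=(\tau_1-\tau_n)/2>0$. Replace $\tau_1$ and $\tau_n$ by their mean $\bar\tau$. The improvement in $S$ is a positive multiple of $\int_0^\infty\Omega\,\Pi\,u^{b-1}du$, where
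$$\Omega=\Phi(\bar\tau u)^2-\Phi(\tau_1u)\Phi(\tau_nu),\qquad\Pi=\prod_{1<i<n}\Phi(\tau_iu).$$
Since $K''\ge\varepsilon$, we have $\Omega\Pi\ge0$ for $u\le1/\tau_1$, and $\Omega\Pi\ge c\varepsilon h^2u^2$ for $u\le1/2$.

For all $u$, Taylor's formula for $y\mapsto\Phi(\bar\tau u+y)\Phi(\bar\tau u-y)$ and (12) give $|\Omega|\le C\varepsilon h^2u^2(1+u)$. For $\tau_1\le1/4$, concavity of the logarithm gives $|\Pi|\le(1+\tau_1u)^{-c/(2\tau_1)}$. The integral over $u>1/\tau_1$ is therefore $o(\varepsilon h^2)$ as $\tau_1\to0$, uniformly in $p$ and $a$. So the improvement is positive when $\tau_1$ is small. ∎

**End of the proof of Theorem A.** Fix $p<4$, so that $F>1$ and $\lambda=0$. By (9) and §4.3, $S(a)-1$ is bounded below on $\{\tau_1>\tau_*\}$ by a positive number depending only on $p$. Since $S(a^{(n)})\to1$, every minimizer has $\tau_1\le\tau_*$ once $n$ is large. Lemma 9(ii) applies. ∎

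**Proof of Theorem C.** Let $D_+=\max\{D,0\}$. For $s=1/\tau\ge2$, inequality (2) and $\Delta(2)\ge c\varepsilon$ imply
$$\Psi(s)\le\max\{1,\Psi(2)\}-c\varepsilon\tau(1-2\tau)-\frac{\theta(s)}{s-1}D_+,\tag{14}$$
$$\Psi(s)\le\Psi(2)+(1-2\tau)(CD_+-c\varepsilon\tau).\tag{15}$$

Suppose the first assertion fails. Then there are dimensions $n\to\infty$, exponents $p=p_n$, and maximizers $a\notin\{a^{(2)},a^{(n)}\}$. By (4) and Lemma 9, $\tau_*<\tau_1\le1/2$ and
$$S(a)\ge\max\{1,\Psi(2)\}-C\varepsilon/n.\tag{16}$$
Comparing with (11) and (14) gives $\sum\tau_i^2(1-2\tau_i)\to0$. Hence $\tau_1\to1/2$, and then the same comparison gives $D_+=o(\varepsilon)$.

As $p\downarrow2$, the formulas $D=1-M_2/G_{\mathbb K}$ and $\varepsilon=1-\mu_2$ give
$$D\sim d(1-\log2)(1/2-1/p),\qquad\varepsilon=O(p-2).$$
So $p_n$ stays away from $2$. Since $\varepsilon$ extends to a positive continuous function on $(2,\infty]$, it stays away from $0$. Along a subsequence, $\tau_2\to1/2$ or $\tau_2\to0$.

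*Case $\tau_2\to1/2$.* Put $x=1-\tau_1-\tau_2$, which is positive because $a\ne a^{(2)}$. Then
$$\sum\tau_i(1-2\tau_i)\le2x,\qquad\sum\tau_i^2(1-2\tau_i)\ge2\tau_2^2x.$$
By (11) and (15), eventually $S(a)<\Psi(2)=S(a^{(2)})$. This contradicts maximality.

*Case $\tau_2\to0$.* Uniformly for $u\in[1/2,1]$ and $i\ge2$, we have $\Phi(\tau_iu)^{1/\tau_i}\to e^{-u}$. On the other hand, $\Phi(\tau_1u)^{1/\tau_1}\le e^{-u-\varepsilon\tau_1u^2/2}$. The AM–GM step in (11) therefore loses an amount bounded away from zero. By (2), this contradicts (16).

This proves the first assertion. Now let $\mathbb K=\mathbb C$. Near zero, $\Phi(x)=e^{-x}(1-\varepsilon x^2/2+O(x^3))$. Dominated convergence, using (13), gives
$$S(a^{(n)})=1-\varepsilon/n+o(1/n)$$
uniformly in $p$. As $p\to\infty$, we have $\varepsilon\to1/3$ and
$$S(a^{(2)})=2^{1-2/p}/G_{\mathbb C}=1-\frac{2\log2}p+O(p^{-2}).$$
Comparing the two expansions locates the transition at $n\sim p/(6\log2)$. ∎
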